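\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\he}{\hat e}
\newcommand{\hf}{\hat f}
\newcommand{\lr}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
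\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\title[The U-duality superalgebra and one-dimensional sheaves]
{The U-duality superalgebra acts on the homology of the moduli spaces of one-dimensional sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mysterious duality between del Pezzo surfaces and M-theory attaches to the blow-up of $\PP^2$ at $n$ points an infinite-dimensional Borcherds superalgebra $\fB_n$, whose root lattice is the Picard group. We prove that $\fB_n$ acts on the localized equivariant homology of the moduli spaces of one-dimensional sheaves on a special such blow-up, summed over all curve classes, and that the adjoint representation is a subquotient. The odd generators are Hecke correspondences along a $(-1)$-curve, and their anticommutator is the hyperplane class of the linear system. It follows that the Gopakumar-Vafa invariants of a local del Pezzo surface, in all degrees and all genera, are given by characters of $\fB_n$.
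\end{abstract}

\maketitle

\section{Introduction}
In 2001, Iqbal, Neitzke and Vafa (\cite{inv}) found a dictionary between rational curves on del Pezzo surfaces and branes in toroidal compactifications of M-theory, and called it a mysterious duality. Henry-Labord\`ere, Julia and Paulot (\cite{hjp}) then observed that the form fields of maximal supergravity are governed by a Borcherds superalgebra $\fB_n$, which extends the exceptional Lie algebra $\fe_n$ and has the Picard group of the surface as its root lattice. In this correspondence the surface supplies the roots, and the superalgebra is defined from them by generators and relations. The purpose of this paper is to obtain the superalgebra itself from the moduli spaces of one-dimensional sheaves.

Let $T=\CC^*$ act on $\CC^2\subset\PP^2$ by $\lambda\cdot(u,v)=(\lambda u,\lambda^3v)$. The closure $\Gamma$ of the curve $v=u^3$ is a cuspidal cubic with a flex at the origin. For $n\geq4$, let $S$ be obtained from $\PP^2$ by $n$ blow-ups, the first at the origin and each later one at the point where the proper transform of $\Gamma$ meets the newest exceptional curve. In the standard basis $H,E_1,\dots,E_n$ of $\Pic(S)$, the surface contains the $T$-invariant smooth rational curves
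$$
C_0=E_n,\qquad C_i=E_i-E_{i+1}\ \ (1\le i\le n-1),\qquad C_n=H-E_1-E_2-E_3 .
$$
They form a basis of $\Pic(S)$. The $(-2)$-curves $C_1,\dots,C_n$ form the Dynkin diagram of $\fe_n$, and the $(-1)$-curve $C_0$ meets only $C_{n-1}$ among them. When $n\le8$, the surface $S$ deforms to a del Pezzo surface of degree $9-n$.

\begin{defi}[\cite{hjp}, see also \cite{cp}]\label{defB}
Put $a_{00}=0$ and $a_{ij}=-C_i\cdot C_j$ for $(i,j)\neq(0,0)$. Let $\fB_n$ be the Lie superalgebra with generators $e_i,f_i,h_i$ $(0\le i\le n)$, of which only $e_0$ and $f_0$ are odd, and relations
\begin{gather}
[h_i,h_j]=0,\qquad [h_i,e_j]=a_{ij}e_j,\qquad [h_i,f_j]=-a_{ij}f_j,\label{r1}\\
[e_i,f_j]=\delta_{ij}h_i,\label{r2}\\
[e_0,e_0]=[f_0,f_0]=0,\label{r3}\\
(\ad e_i)^{1-a_{ij}}e_j=(\ad f_i)^{1-a_{ij}}f_j=0\qquad(i\geq1,\ j\neq i).\label{r4}
\end{gather}
It is graded by $\Pic(S)$ with $\deg e_i=-\deg f_i=C_i$. We call $w(\beta)=-K_S\cdot\beta$ the \emph{level} of $\beta\in\Pic(S)$.
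\end{defi}

The level zero part of $\fB_n$ is spanned by $\fe_n$ and $h_0$. For $n=6$ the next levels have dimensions $27,27,78,351,\dots$.

For a nonzero effective class $\beta$, let $\bM_\beta$ be the moduli space of stable one-dimensional sheaves $F$ on $S$ with $c_1(F)=\beta$ and $\chi(F)=1$. Let $\bM_{-\beta}$ be the moduli space of the complexes $G[1]$, where $G$ is stable with $c_1(G)=\beta$ and $\chi(G)=-1$. Let $\bM_0=S$ parameterize the skyscraper sheaves, and let $\bM_\beta$ be empty for the remaining classes. These are projective schemes, independent of the polarization. We work over the field $\QQ(\hbar)$, where $H_T^*(pt,\QQ)=\QQ[\hbar]$, and set
$$
\cH=\bigoplus_{\beta\in\Pic(S)}\cH_\beta,\qquad
\cH_\beta=H^T_*(\bM_\beta,\QQ)\otimes_{\QQ[\hbar]}\QQ(\hbar).
$$
Here $H_*^T$ is the equivariant Borel-Moore homology, so each $\cH_\beta$ has finite dimension. We call a $\fB_n$-module \emph{integrable} if all $e_i$ and $f_i$ act locally nilpotently.

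\begin{theo}\label{mainthm}
Let $n\geq4$.
\begin{enumerate}
\item The Hecke correspondences along $C_0,\dots,C_n$ make $\cH$ an integrable $\Pic(S)$-graded $\fB_n$-module.
\item The submodule generated by the class of the point $\cO_{C_0}\in\bM_{C_0}$ has the adjoint representation of $\fB_n$ as a graded quotient.
\end{enumerate}
\end{theo}

Let us outline the proof. The operators $e_i$ and $f_i$ add and remove a copy of $\cO_{C_i}(-1)$. Their commutator is supported on the diagonal, and we compute it as a residue. For a $(-2)$-curve the answer is a number. For the $(-1)$-curve it is a divisor class, namely the pull-back $A$ of the hyperplane class under the support map $\pi:\bM_\beta\lr|\beta|$. In ordinary homology, $A$ is nilpotent and commutes with all the other operators. Its equivariant lift, on the other hand, changes by $\hbar$ when $C_{n-1}$ is added to the support. After division by $\hbar$ it becomes the Cartan element $h_0$. No smoothness of $\bM_\beta$ is used, which is why the indefinite cases $n\geq10$ are included.

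The even generators are not new. Following Nakajima (\cite{nak1,nak2}), Yoshioka (\cite{yos}) constructed the action of the Lie algebra of a configuration of $(-2)$-curves of finite or affine type, including the case of one-dimensional sheaves with $\chi=1$. We also follow him in admitting complexes as stable objects. Those operators preserve the level, whereas $\fB_n$ connects all levels. Modifications along a $(-1)$-curve were studied in positive rank by Nakajima and Yoshioka (\cite{ny}); see \cite{tor} for their relation with the quantum toroidal algebra of $\mathfrak{gl}_{1|1}$. The method of computing a commutator through its support and a residue is that of Negu\c{t} (\cite{neg}). A different approach to the mysterious duality, by rational homotopy theory, is due to Sati and Voronov (\cite{sv}).

In \S3 we apply Theorem \ref{mainthm} to curve counting. Let $X$ be a del Pezzo surface of degree $9-n$ with $4\le n\le8$, and identify $\Pic(X)$ with $\Pic(S)$. For $w(\beta)>0$, the moduli space $\bM_\beta(X)$ is smooth of dimension $\beta^2+1$. Let $P_\bullet$ be the perverse filtration of $\pi$, indexed symmetrically about $0$, and put $b_{\beta,k}=\dim\Gr^P_kH^*(\bM_\beta(X))$. As there is no odd cohomology (\cite{mar}), the Gopakumar-Vafa invariants $n_{g,\beta}$ of the local surface $K_X$, in the sense of \cite{mt}, are given by
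$$
\sum_k b_{\beta,k}(-y)^k=(-1)^{\beta^2+1}\sum_{g\geq0}n_{g,\beta}(y^{1/2}+y^{-1/2})^{2g}.
$$

\begin{theo}\label{gvthm}
For each integer $k$ there is an integrable graded $\fB_n$-module $V_k$, concentrated in positive levels, such that
$$
b_{\beta,k}=\delta_{k0}\dim(\fB_n)_\beta+\dim(V_k)_\beta\qquad\text{for all $\beta$ with $w(\beta)>0$.}
$$
In particular $\dim(\fB_n)_\beta\le|n_{0,\beta}|$.
\end{theo}

In physics, the invariants of a fixed level are known to fall into representations of $\fe_n$ (\cite{hkp}). Theorem \ref{gvthm} relates different levels. Since pull-back to a blow-up preserves the moduli spaces (\cite[Proposition 3.10]{cgkt}, \cite[Lemma 3.1]{zhao}), it covers the del Pezzo surfaces of higher degree as well. For instance, $\bM_{dH}$ is the space $\bM_d$ of plane sheaves with Hilbert polynomial $dm+1$ studied by Choi and Chung (\cite{cc}), and $A$ is one of their two generators of its nef cone.

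\section{Proof of Theorem \ref{mainthm}}
All Chern classes in this section are equivariant. Near a general point of $C_3$, the functions $u$ and $v/u^3$ are coordinates on $S$, of weights $1$ and $0$. We take for $\hbar$ the weight of $\Lambda^2T_S$ at such a point. The bundle $K_S$ is trivial on each $(-2)$-curve and $C_1\cup\dots\cup C_n$ is connected. Hence
\begin{equation}\label{weight}
c_1(T_S)|_{C_i}=\hbar\qquad(1\le i\le n).
\end{equation}
Let $B_i=\cO_{C_i}(-1)$, with a fixed $T$-linearization. Then $\RHom(B_0,B_0)=\CC$. For $i\geq1$, the nonzero groups $\Ext^k(B_i,B_i)$ are $\CC$ for $k=0$ and a line of weight $\hbar$ for $k=2$.

\subsection{Hecke correspondences}
We call the points of the spaces $\bM_\beta$ \emph{stable objects}. They have a uniform description. Tilt the category of sheaves of dimension at most one at slope $0$. The resulting heart $\cA$ is generated under extensions by the sheaves all of whose nonzero quotients have $\chi>0$, and by the shifts $G[1]$ of the sheaves all of whose subsheaves have $\chi\le0$. We have $\chi\geq0$ on $\cA$. The objects with $\chi=0$, which we call \emph{null}, are the shifts of the semistable sheaves of slope $0$. In particular $B_i[1]$ is a simple object of $\cA$.

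An object is stable if and only if it lies in $\cA$, has $\chi=1$, and has no nonzero null subobject. Indeed, let $F$ have these three properties. If its cohomology sheaf in degree $0$ is nonzero, then the one in degree $-1$ gives a null subobject and so vanishes. Thus $F$ is a sheaf whose proper subsheaves have $\chi\le0$, that is, a stable one-dimensional sheaf or a skyscraper sheaf. Otherwise $F=G[1]$ and all nonzero subsheaves of $G$ have $\chi\le-1$, that is, $G$ is stable. The converse is immediate.

\begin{lemm}\label{stab}
Let $B=B_i$.
\begin{enumerate}
\item Let $B\xrightarrow{a}F^+\lr F\xrightarrow{b}B[1]$ be an exact triangle. If $F^+$ is stable, then $F$ is stable if and only if $a\neq0$. If $F$ is stable, then $F^+$ is stable if and only if $b\neq0$.
\item If $F$ is stable, then $\RHom(B,F)$ and $\RHom(F,B)[1]$ have cohomology only in degrees $0$ and $1$.
\end{enumerate}
\end{lemm}
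\begin{proof}
(1) Suppose that $F^+$ is stable. Then $0\lr F^+\lr F\lr B[1]\lr0$ is exact in $\cA$. A null subobject of $F$ meets $F^+$ trivially and therefore embeds in the simple object $B[1]$. So a nonzero one exists exactly when the sequence splits, which means $a=0$. Suppose next that $F$ is stable. If $b\neq0$, then $b$ is surjective in $\cA$ and its kernel $F^+$ is stable. If $b=0$, then $F^+=B\oplus F$ is not stable.

(2) We have $\Ext^k(B,F)=\Hom(B[1],F[k+1])=0$ for $k<0$, where for $k=-1$ we use that $F$ has no null subobject. Both $B[1]$ and $(B\otimes K_S)[1]$ lie in $\cA$, so $\Ext^k(F,B)=\Ext^k(F,B\otimes K_S)=0$ for $k\le0$. By Serre duality $\Ext^k(B,F)=0$ for $k\geq2$. Finally, for $k\geq3$ the group $\Ext^k(F,B)=\Ext^{2-k}(B\otimes K_S^{-1},F)^*$ can be nonzero only if $k=3$ and $F=G[1]$. It is then dual to $\Hom(B\otimes K_S^{-1},G)$, which vanishes because $B\otimes K_S^{-1}$ is stable with $\chi\geq0$.
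\end{proof}

We use derived moduli spaces so that no transversality has to be checked. Let $\fM_\beta$ be the derived stack of stable objects $F$ of class $\beta$ with a trivialization of $\det R\Gamma(F)$ (see \cite{stv} for the derived stack of perfect complexes and the determinant). Scalars act on this line with weight $\chi(F)=1$. So the classical truncation of $\fM_\beta$ is $\bM_\beta$, and there is a $T$-equivariant universal object $\cF$. By Lemma \ref{stab}(2), the relative complexes
$$
\cK_i=\RHom(B_i,\cF),\qquad \cL_i=\RHom(\cF,B_i)[1]
$$
are perfect of amplitude $[0,1]$ on $\fM_\beta$. By the Riemann-Roch theorem, $\rk\cL_i=-\rk\cK_i=\beta\cdot C_i$.

Let $Z_i$ be the derived stack of exact triangles
\begin{equation}\label{hecke}
B_i\otimes N\lr F^+\lr F\lr B_i\otimes N[1]
\end{equation}
with $F\in\fM_\beta$, $F^+$ stable and $N$ a line. Since $R\Gamma(B_i)=0$, the trivialization for $F$ induces one for $F^+$, and we have projections
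$$
\fM_\beta\xleftarrow{\ p\ }Z_i\xrightarrow{\ q\ }\fM_{\beta+C_i}.
$$
For a perfect complex $V=[V^0\lr V^1]$, let $\PP(V)$ be the derived zero locus of $\cO(-1)\lr V^1$ in the bundle of lines $\PP(V^0)$. It parameterizes the nowhere vanishing maps from a line to $V$. By Lemma \ref{stab}(1),
\begin{itemize}
\item $p$ identifies $Z_i$ with $\PP(\cL_i)$, and $N=\cO(1)$;
\item $q$ identifies $Z_i$ with $\PP(\cK_i)$, and $N=\cO(-1)$.
\end{itemize}
Hence $p$ and $q$ are proper and quasi-smooth. A quasi-smooth morphism $s:W\lr M$ has a relative fundamental class $[s]\in H_T^*(W,s^!\QQ)$, which is compatible with composition and with derived base change (\cite[\S3]{khan}). We denote the resulting pull-back on homology by $s^!$, and define
$$
\he_i=q_*p^!:\cH_\beta\lr\cH_{\beta+C_i},\qquad
\hf_i=p_*q^!:\cH_{\beta+C_i}\lr\cH_\beta .
$$

For a $K$-theory class $V$, write $c(V,z)=\sum_k c_k(V)z^{\rk V-k}$, and let $\Res_z$ be the coefficient of $z^{-1}$. For a polynomial $\phi$, the projective bundle formula gives
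\begin{equation}\label{proj}
p_*\big(\phi(c_1N)[p]\big)=\Res_z\frac{\phi(z)}{c(\cL_i,z)},\qquad
q_*\big(\phi(c_1N)[q]\big)=-\Res_y\frac{\phi(y)}{c(\cK_i,-y)},
\end{equation}
where the fractions are expanded in descending powers of the variable.

\subsection{The commutators}
Let
$$
\eta=c_1(\cL_0)-c_1(\cK_0)\in H^2_T(\bM_\beta).
$$
By Serre duality, $c_1(\cL_0)=c_1\RHom(B_0\otimes K_S^{-1},\cF)$. If we forget the torus, then $[B_0\otimes K_S^{-1}]-[B_0]$ is the class of a point $x$. So $\eta$ is an equivariant lift of $c_1(\cF|_x)$, which for effective $\beta$ is the divisor $A$. The following proposition is the main step.

\begin{prop}\label{comm}
We have $\he_i\hf_j=\hf_j\he_i$ for $i\neq j$. On $\cH_\beta$, with $m=\beta\cdot C_i$, we have
$$
\he_i\hf_i-\hf_i\he_i=
\begin{cases}
(-1)^m\,m,&\text{if } i\geq1;\\
(-1)^m\,\eta,&\text{if } i=0.
\end{cases}
$$
\end{prop}
\begin{proof}
We first compare the two correspondences. Consider the derived stack of all exact triangles of perfect complexes
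$$
(B_i\otimes N_1)\oplus(B_j\otimes N_2)\xrightarrow{(a_1,a_2)}F^+\lr F^-
\xrightarrow{(b_1,b_2)}(B_i\otimes N_1)[1]\oplus(B_j\otimes N_2)[1],
$$
with lines $N_1,N_2$ and a trivialization of $\det R\Gamma(F^+)$. Such a triangle is determined by $(F^+,a_1,a_2)$, and also by $(F^-,b_1,b_2)$. There are canonical identifications
$$
F_1:=\operatorname{cone}(a_1)=\operatorname{cone}(b_2)[-1],\qquad
F_2:=\operatorname{cone}(a_2)=\operatorname{cone}(b_1)[-1].
$$
We require $F_1\in\fM_\beta$ and $F_2\in\fM_{\beta+C_i-C_j}$. Let $W^\pm$ be the open substack on which $F^\pm$ is stable as well, and let $s^\pm$ and $t^\pm$ be the maps given by $F_1$ and $F_2$. Then
$$
W^+=Z_i\times_{\fM_{\beta+C_i}}Z_j,\qquad W^-=Z_j\times_{\fM_{\beta-C_j}}Z_i,
$$
so base change gives $\hf_j\he_i=t^+_*(s^+)^!$ and $\he_i\hf_j=t^-_*(s^-)^!$.

Take a point of $W^+\setminus W^-$. As $F^-$ is the cone of $B_j\otimes N_2\lr F_1$, this map is zero by Lemma \ref{stab}(1). So the nonzero map $a_2$ factors through $a_1$. This forces $i=j$ and $F_1\cong F_2$. Similarly, at a point of $W^-\setminus W^+$ the map $b_1$ factors through $b_2$, and again $i=j$ and $F_1\cong F_2$. For $i\neq j$ we obtain $W^+=W^-$, which proves the first assertion.

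Let $i=j$, and let $\mathrm{pr}:\bM_\beta\times\bM_\beta\lr\bM_\beta$ be the first projection. The two operators are induced by the classes
$$
c^\pm=(s^\pm,t^\pm)_*[s^\pm]\in H_T^*(\bM_\beta\times\bM_\beta,\mathrm{pr}^!\QQ).
$$
We have just seen that $c^+$ and $c^-$ agree off the diagonal $\Delta$. By the localization sequence, $c^--c^+=\Delta_*\gamma$ for a class $\gamma$ in $H_T^*(\bM_\beta,\Delta^!\mathrm{pr}^!\QQ)=H_T^*(\bM_\beta)$. Thus the commutator is the multiplication by $\gamma$. Pushing forward along $\mathrm{pr}$, we find $\gamma=s^-_*[s^-]-s^+_*[s^+]$.

Each $s^\pm$ is a tower of two projectivizations, so \eqref{proj} applies. Put $R=\RHom(B_i,B_i)$ and
$$
k(y)=c(\cK_i,-y),\qquad l(z)=c(\cL_i,z),\qquad \zeta(z)=c(R,z),
$$
where $\cK_i$ and $\cL_i$ are taken on $\bM_\beta$. The variables $z$ and $y$ stand for $c_1(N_1)$ and $c_1(N_2)$. In $K$-theory,
$$
\RHom(B_i,F^+)=\cK_i+R\otimes N_1,\qquad \RHom(F^-,B_i)[1]=\cL_i+R\otimes N_2^{-1}.
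$$
Therefore both $s^+_*[s^+]$ and $s^-_*[s^-]$ are of the form
$$
-\Res_z\Res_y\frac{1}{k(y)\,l(z)\,\zeta(z-y)},
$$
where $1/\zeta(z-y)$ is expanded in descending powers of $y$ for $s^+$ and of $z$ for $s^-$. For any $c$, the second expansion of $1/(z-y+c)$ minus the first is a formal delta function. Multiplying it by $1/k(y)$ and applying $\Res_y$ gives $1/k(z+c)$.

If $i=0$, then $\zeta(z)=z$ and $k(z)l(z)=(-1)^m(1+\eta z^{-1}+\cdots)$. Hence
$$
\gamma=-\Res_z\frac1{k(z)l(z)}=(-1)^m\eta .
$$
If $i\geq1$, then $1/\zeta(z)=\hbar^{-1}\big(z^{-1}-(z+\hbar)^{-1}\big)$. Serre duality and \eqref{weight} give $l(z)k(z+\hbar)=(-1)^m$. Since $k(z)$ has leading term $(-z)^{-m}$, we obtain
$$
\gamma=-\frac{(-1)^m}{\hbar}\Res_z\Big(\frac{k(z+\hbar)}{k(z)}-1\Big)=(-1)^m m
$$
after inverting $\hbar$.
\end{proof}

\begin{lemm}\label{eta}
We have $\eta\he_j-\he_j\eta=-a_{0j}\hbar\,\he_j$ and $\eta\hf_j-\hf_j\eta=a_{0j}\hbar\,\hf_j$.
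\end{lemm}
\begin{proof}
By \eqref{hecke}, on $Z_j$ we have
$$
q^*\eta-p^*\eta=-c_1\RHom(B_j\otimes N,B_0)-c_1\RHom(B_0,B_j\otimes N).
$$
For $j=0$ the two complexes are $N^{-1}$ and $N$, and for $j\neq0,n-1$ they are zero. For $j=n-1$ they are lines placed in degree one, and by Serre duality and \eqref{weight} the first Chern classes of these lines add up to $\hbar$. Hence $q^*\eta-p^*\eta=-a_{0j}\hbar$ in all cases, and the lemma follows from the projection formula.
\end{proof}

\begin{lemm}\label{nil}
We have $\he_0^{\,2}=\hf_0^{\,2}=0$. All $\he_i$ and $\hf_i$ are locally nilpotent.
\end{lemm}
\begin{proof}
Let $G$ be the derived stack of triangles $B_0\otimes V\lr F^{++}\lr F$, where $V$ has rank two, $F\in\fM_\beta$ and $F^{++}$ is stable. By applying Lemma \ref{stab}(1) twice, we see that $G$ is the derived Grassmannian of planes in $\cL_0$ over $\fM_\beta$, and also that of planes in $\cK_0$ over $\fM_{\beta+2C_0}$. So both of its projections are proper and quasi-smooth. The operators $\he_0^{\,2}$ and $\hf_0^{\,2}$ are given by the correspondence $Y=Z_0\times_{\fM_{\beta+C_0}}Z_0$ of chains $F^{++}\lr F^+\lr F$. As $\RHom(B_0,B_0)=\CC$, the functor $V\mapsto B_0\otimes V$ is fully faithful over any base. Hence a point of $Y$ is the same as a point of $G$ together with a line in $V$. Both projections of $Y$ thus factor through a $\PP^1$-bundle $\rho:Y\lr G$, and $\rho_*\rho^!=0$.

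Since $\Ext^1(B_i,B_i)=0$, in any triangle \eqref{hecke} we have
$$
\dim\Hom(B_i,F)=\dim\Hom(B_i,F^+)-1,\quad \dim\Ext^1(F^+,B_i)=\dim\Ext^1(F,B_i)-1.
$$
These dimensions are bounded on each $\bM_\beta$. So the correspondences defining $\hf_i^{\,r}$ and $\he_i^{\,r}$ on $\cH_\beta$ are empty for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(1)]
It remains to choose signs. For $\beta=\sum x_jC_j$, let
$$
\sigma_i(\beta)=\sum_{j<i}x_j\,C_i\cdot C_j,\qquad \tau_i(\beta)=\sum_{j\geq i}x_j\,C_i\cdot C_j,
$$
so that $\sigma_i(\beta)+\tau_i(\beta)=\beta\cdot C_i$. On $\cH_\beta$ we define
$$
e_i=(-1)^{\sigma_i(\beta)}\he_i,\qquad
f_i=-(-1)^{\tau_i(\beta)}\hbar^{-\delta_{i0}}\hf_i,\qquad
h_i=\begin{cases}-\beta\cdot C_i,&\text{if } i\geq1;\\ -\eta/\hbar,&\text{if } i=0.\end{cases}
$$
The relations \eqref{r1} follow from the grading and Lemma \ref{eta}, and \eqref{r3} and the integrability follow from Lemma \ref{nil}.

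We check \eqref{r2} with Proposition \ref{comm}. For $i\neq j$ we have $\sigma_i(C_j)=\tau_j(C_i)$, and so $e_if_j=f_je_i$. For $i=j$ we have $\sigma_i(C_i)=0$ and $\tau_i(C_i)=C_i^2$. This is even for $i\geq1$ and odd for $i=0$. With $m=\beta\cdot C_i$, we get
\begin{align*}
e_if_i-f_ie_i&=-(-1)^m(\he_i\hf_i-\hf_i\he_i)=h_i\qquad(i\geq1),\\
e_0f_0+f_0e_0&=-(-1)^m\hbar^{-1}(\he_0\hf_0-\hf_0\he_0)=h_0.
\end{align*}

Finally, let $i\geq1$ and $j\neq i$. Under $\mathfrak{sl}_2=\langle e_i,h_i,f_i\rangle$, the space $\cH$ is a sum of finite-dimensional submodules $U$. By \eqref{r1} and \eqref{r2}, the operator $\theta=(\ad e_i)^{1-a_{ij}}e_j$ commutes with $f_i$ and has weight $2-a_{ij}>0$. The $\mathfrak{sl}_2$-module $\Hom(U,\cH)$ is locally finite, so it has no lowest weight vector of positive weight. Hence $\theta|_U=0$ for all $U$. The same argument applies to the $f$'s, which proves \eqref{r4}.
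\end{proof}

\subsection{The adjoint representation}
Let $\fh\subset\fB_n$ be the span of $h_0,\dots,h_n$, which is the part of degree $0$. The matrix $(a_{ij})$ is symmetric with nonpositive off-diagonal entries, and $\fB_n$ is the associated Borcherds-Kac-Moody superalgebra. We use the Gabber-Kac theorem for such superalgebras (\cite[Chapter 2]{ray}):
\begin{equation}\label{gk}
\text{a graded ideal of $\fB_n$ which meets $\fh$ trivially is zero.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}(2)]
The spaces $\bM_{C_i}=\{\cO_{C_i}\}$ and $\bM_{-C_i}=\{\cO_{C_i}(-2)[1]\}$ are points, and $\bM_{C_i-C_j}$ is empty for $i\neq j$. Let $v_i\in\cH_{C_i}$ be the class of the point. In $\cH_0=H_T^*(S)\otimes\QQ(\hbar)$, put
$$
u_0=\hbar^{-1}[C_0]\,c_1(T_S),\qquad u_i=[C_i]\quad(i\geq1).
$$
These vectors are linearly independent, because $\hbar u_0,u_1,\dots,u_n$ reduce to independent classes in $H^*(S)$. On $\bM_0=S$ we have $c_1(\cK_0)=c_1(\cL_0)=-[C_0]$. So $\eta=0$ there, and $\fh$ annihilates $\cH_0$.

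The correspondence $Z_i$ between $\bM_0$ and $\bM_{C_i}$ is the divisor $C_i\subset S$, with the triangles $\cO_{C_i}(-x)\lr\cO_{C_i}\lr\cO_x$. The pull-back $p^!$ is the restriction to $C_i$. The class $q^!v_i$ is the Euler class of the bundle on $C_i$ with fibers $\Ext^1(\cO_{C_i}(-x),\cO_{C_i})$. This bundle is zero for $i\geq1$. For $i=0$, the long exact sequences give
$$
\Ext^1(\cO_{C_0}(-x),\cO_{C_0})\cong\Ext^1(\cO_{C_0}(-x),\cO_x)\cong\Ext^2(\cO_x,\cO_x)=\Lambda^2T_xS.
$$
Therefore, for $\xi\in\cH_0$,
\begin{equation}\label{loc1}
e_j\xi=\Big(\int_{C_j}\xi\Big)v_j,\qquad f_0v_0=u_0,\qquad f_iv_i=-u_i\quad(i\geq1).
\end{equation}
By \eqref{weight}, $\int_{C_j}u_i=-a_{ij}$ for $(i,j)\neq(0,0)$. This also holds for $i=j=0$, since $v_0\in e_0\cH_0$ implies $e_0u_0=h_0v_0-f_0e_0v_0=0$.

By \eqref{r2} and \eqref{loc1}, we have $e_jf_j\xi=-(\int_{C_j}\xi)u_j$ for all $j$. Hence the line $\cH_{-C_j}$ has a generator $v_j^-$ with $e_jv_j^-=u_j$, and $f_j\xi=-(\int_{C_j}\xi)v_j^-$. In summary,
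\begin{equation}\label{loc2}
e_ju_i=-a_{ij}v_j,\qquad f_ju_i=a_{ij}v_j^-,\qquad e_jv_j^-=u_j.
\end{equation}
The formulas \eqref{loc1} and \eqref{loc2} for $v_i,u_i,v_i^-$ are the same as those for $e_i,h_i,f_i$ in the adjoint representation.

Let $D\subset\cH\oplus\fB_n$ be spanned by the vectors $(u_i,h_i)$, the monomials in the $e$'s applied to the $(v_i,e_i)$, and the monomials in the $f$'s applied to the $(v_i^-,f_i)$. Each of these vectors is an eigenvector of $\fh$. Moving $f_j$ through the $e$'s, or $e_j$ through the $f$'s, by \eqref{r2}, we see that $D$ is a graded submodule. Its part of degree $0$ is spanned by the $(u_i,h_i)$. As the $u_i$ are independent, the ideal $D\cap\fB_n$ meets $\fh$ trivially, and so it is zero by \eqref{gk}. Thus $D$ is the graph of a surjection $U\lr\fB_n$, where $U\subset\cH$ is its projection. The Dynkin diagram is connected, so $U$ is generated by $v_0$.
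\end{proof}

\section{Gopakumar-Vafa invariants of del Pezzo surfaces}
In this section we assume $4\le n\le8$ and prove Theorem \ref{gvthm}. The point to settle is that the action respects the perverse filtration.

Moving the $n$ centers of the blow-up along the smooth locus of $\Gamma$, we obtain a family of surfaces containing $S$. On each member the proper transform of $\Gamma$ is an irreducible anticanonical curve of positive self-intersection, so $-K$ is nef. The general member is a del Pezzo surface, and it deforms to $X$ through del Pezzo surfaces.

On any of these surfaces and for $w(\beta)>0$, let $Q_\beta=R\pi_*\QQ[\beta^2+1]$. We define $P_k$ to be the image of the hypercohomology of ${}^p\tau_{\le k}Q_\beta$. On $S$ we use the same definition for the equivariant cohomology.

\begin{lemm}\label{deform}
Let $w(\beta)>0$. The spaces $\bM_\beta$ form a smooth projective family of relative dimension $\beta^2+1$, in which the filtration $P_\bullet$ is locally constant. Moreover $\dim\Gr_k^P\cH_\beta=b_{\beta,k}$.
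\end{lemm}
\begin{proof}
Let $F$ be stable, and suppose that a map $F\lr F\otimes K$ has image $I\neq0$. Then $\chi(I)\geq1$. Since $-K$ is nef, the subsheaf $I\otimes K^{-1}\subset F$ has $\chi\geq1$ and so equals $F$. This gives $1=\chi(I)+w(\beta)\geq2$, which is absurd. Hence $\Ext^2(F,F)=0$ and the family is smooth. The perverse filtration is determined by the grading and the cup product with $A$ (\cite[Proposition 5.2.4]{dcm}), and $A=c_1(\cF|_x)$ is locally constant.

The equivariant cohomology of the smooth projective variety $\bM_\beta$ is a free $\QQ[\hbar]$-module whose reduction modulo $\hbar$ is the ordinary cohomology. The same then holds for each direct summand of $Q_\beta$, and the last assertion follows from the equivariant decomposition theorem.
\end{proof}

\begin{lemm}\label{support}
On a del Pezzo surface of degree at most five, let $C$ be a $(-1)$-curve, let $w(\beta)>0$, and put $\beta'=\beta+C$. Embed $|\beta|$ in $|\beta'|$ by adding $C$. Then the perverse cohomology sheaves of $Q_\beta$ and of $Q_{\beta'}$ have no simple summand in common.
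\end{lemm}
\begin{proof}
We may assume that there is a sheaf $F\in\bM_{\beta'}$. If $\beta'\cdot\ell<0$ for a $(-1)$-curve $\ell$, then $\chi(F,\cO_\ell(-1))>0$. As $\Hom(F,\cO_\ell(-1))=0$, Serre duality gives a nonzero map $\cO_\ell\lr F$. By stability $F=\cO_\ell$, which contradicts $w(\beta')\geq2$. Hence $\beta'$ is nef, and $|\beta'|$ has no fixed component.

If $\beta'$ is big, it is the pull-back of an ample class on a del Pezzo surface, with the same moduli space and support map (\cite[Lemma 3.1]{zhao}). For an ample class, every simple summand of the perverse cohomology of $Q_{\beta'}$ is supported on the whole linear system. This is the support theorem of Maulik and Shen (\cite[Theorem 0.4]{ms}), extended from toric to all del Pezzo surfaces by Yuan (\cite{yuan}). Since $|\beta|$ is a proper subspace, we are done in this case.

Otherwise $\beta'$ is a multiple of the fiber class of a conic bundle. A nonzero section of $F$ generates a subsheaf $\cO_D$, where $D$ is a curve supported in the fibers. We have $H^1(\cO_D)=0$, so $\chi(\cO_D)\geq1$ and $F=\cO_D$. Thus $\pi$ is injective on the smooth curve $\bM_{\beta'}$, and all summands of $Q_{\beta'}$ have one-dimensional support. On the other hand, $\bM_\beta$ is finite because $\beta^2+1=-2\beta'\cdot C\le0$.
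\end{proof}

\begin{prop}\label{perv}
Between spaces $\cH_\beta$ of positive level, the operators $e_i$, $f_i$ and $h_i$ preserve $P_\bullet$.
\end{prop}
\begin{proof}
The class $\eta$ differs from the pull-back of an equivariant hyperplane class of $|\beta|$ by a locally constant multiple of $\hbar$. This settles the case of the $h_i$.

Let $\beta'=\beta+C_i$. Both moduli spaces are unobstructed, so $\he_i$ and $\hf_i$ are the convolutions with the virtual class of $Z_i$. This class lives on $\bM_\beta\times_{|\beta'|}\bM_{\beta'}$ and has homological degree
$$
2(\beta^2+\beta\cdot C_i)=\dim\bM_\beta+\dim\bM_{\beta'}-\delta_{i0}.
$$
By \cite[\S8.6]{cg}, the operators are induced by equivariant morphisms
$$
Q_\beta\lr Q_{\beta'}[\delta_{i0}],\qquad Q_{\beta'}\lr Q_\beta[\delta_{i0}].
$$
For $i\geq1$ they therefore preserve $P_\bullet$.

For $i=0$ we treat $\he_0$; the proof for $\hf_0$ is the same. This operator sends $P_k$ into $P_{k+1}$, and the resulting map $\Gr_k^P\lr\Gr^P_{k+1}$ is induced by
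$$
\psi:{}^pH^k(Q_\beta)\lr{}^pH^{k+1}(Q_{\beta'}).
$$
The $(-1)$-curve $C_0$, and with it $Z_0$ and its virtual class, deform with the surface. On a del Pezzo member of the family, $\psi=0$ by Lemma \ref{support}. By Lemma \ref{deform}, $\he_0$ then preserves $P_\bullet$ on the ordinary cohomology for $S$ as well. So on $S$ the map $\psi$ is zero on ordinary hypercohomology. Its source and target are semisimple, so its image $I$ is a direct summand of both. It follows that $I$ has no hypercohomology, and hence no equivariant hypercohomology. Therefore $\psi$ is zero on equivariant hypercohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gvthm}]
Let $U'$ be the kernel of the surjection $U\lr\fB_n$ of Theorem \ref{mainthm}(2), and put $W=U'\oplus\cH/U$.

We first look at level zero. Let $w(\beta)=0$ and $\beta\neq0$. A stable object $F$ of class $\beta$ is supported away from the proper transform of $\Gamma$, so $F\otimes K_S\cong F$ and $-\beta^2=\chi(F,F)\le2$. As $K_S^\perp$ is the root lattice of $\fe_n$ with the negative definite form, $\beta$ is a root. If $F'$ is another stable object of class $\beta$, then $\chi(F,F')=2$. So there is a nonzero map between them in one direction, and $F\cong F'$. Hence $\dim\cH_\beta\le\dim(\fB_n)_\beta$, and $W_\beta=0$. Also $W_{C_0}=0$. Therefore $f_0$ annihilates the level one part of $W$, and the part $V\subset W$ of positive level is a submodule.

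Give $V$ and the positive level part $\fB_+$ of $\fB_n=U/U'$ the filtrations induced by $P_\bullet$. By Proposition \ref{perv}, each $V_k=\Gr^P_kV$ is an integrable $\fB_n$-module. By Lemma \ref{deform},
$$
b_{\beta,k}=\dim(\Gr_k^P\fB_+)_\beta+\dim(V_k)_\beta .
$$
It remains to show that $\Gr^P_k\fB_+=0$ for $k\neq0$. The space $\fB_+$ is spanned by the monomials in the $\ad e_i$ applied to $e_0$, and $v_0\in P_0$ since $\bM_{C_0}$ is a point. Thus $P_0\fB_+=\fB_+$. The level one part of $\fB_+$ is an integrable $\fe_n$-module generated by the lowest weight vector $e_0$, so it is irreducible. Its intersection with $P_{-1}\fB_+$ is a submodule not containing $e_0$, and is therefore zero. By Proposition \ref{perv}, $P_{-1}\fB_+$ is then stable under all generators of $\fB_n$. It vanishes by \eqref{gk}.
\end{proof}

\begin{exam}
Table \ref{tab} lists the first levels for a cubic surface. The genus zero invariants of the local cubic surface are $27,-54,243,-1728$, and the dimensions for $\fB_6$ are taken from \cite{cp}. In level one, the $27$ lines account for all of $\cH$. In level two there are $27$ pencils of conics, and each $\bM_\beta\cong\PP^1$ contributes one dimension to the adjoint representation and one to $V_0$. The modules $V_{\pm1}$ begin with the anticanonical class, which is the first class of positive genus.
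\end{exam}

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
Level & $\dim\cH$ & $\dim\fB_6$ & $\dim V_0$ & $\dim V_1=\dim V_{-1}$\\
\hline
1 & 27 & 27 & 0 & 0\\
2 & 54 & 27 & 27 & 0\\
3 & 243 & 78 & 157 & 4\\
4 & 1728 & 351 & 1107 & 135\\
\hline
\end{tabular}
\medskip
\caption{The first levels of $\cH$ for $n=6$}\label{tab}
\end{table}

\begin{rema}
The action of $\fB_n$ uses the special surface $S$ and requires $\hbar$ to be inverted. Its consequence for a general del Pezzo surface is the equality of dimensions in Theorem \ref{gvthm}. We have not determined the composition factors of the modules $V_k$.
\end{rema}

\end{document}
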